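\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{\bf Theorem}[section]
\newtheorem{Lem}[Thm]{\bf Lemma}
\newtheorem{Cor}[Thm]{\bf Corollary}

\newcommand{\no}{\noindent}
\newcommand{\M}{{\mathsf{M}}}
\newcommand{\T}{{\mathsf{T}}}
\newcommand{\N}{{\mathbb{N}}}
\newcommand{\Num}{{\mathfrak{P}}}
\newcommand{\bx}{{\mathbf{x}}}

\begin{document}

\title{Landen Transformations and the Composition of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 68W30; Secondary 68Q25}


\begin{abstract}
We construct a Landen transformation for residue integrals with several
parameters. It is used to compute $f(g) \bmod h$, for polynomials of degree
$n$ over any commutative ring, in $n \, 2^{O(\sqrt{\log n})}$ ring operations,
and to obtain an almost linear algebraic algorithm for multivariate
multipoint evaluation over every field.
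\end{abstract}

\maketitle

\section{Introduction} \label{sec-intro}

Let $K$ be a commutative ring with identity, let $h \in K[z]$ be monic of
degree $n$, and let $f, g \in K[z]$ have degree less than $n$. The problem of
{\em modular composition} is to find the coefficients of
\begin{equation}
f(g(z)) \bmod h(z). \label{problem}
\end{equation}
The {\em cost} of an algorithm is the number of additions, subtractions and
multiplications it performs in $K$. Products and remainders of polynomials
have cost $n^{1+o(1)}$. Whether the same is true of (\ref{problem}) has been an
open question, even for $K = \mathbb{C}$ and with divisions and random choices
allowed; see \cite{akr}, and \cite[Problem 2.4]{bcs} and
\cite[Research problem 12.19]{gg} for its origins.

We answer this question affirmatively. The cost of (\ref{problem}) is shown to
be $O(\T(n))$, where
\begin{equation}
\T(n) := n \, 2^{4 \sqrt{\log n}} \, \log^{6} n \label{bound}
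\end{equation}
and $\log x$ stands for $\max(1, \log_{2} x)$. The algorithm is a
straight-line program with integer constants. It depends only on $n$, has no
divisions or tests, and is correct for every input over every $K$.

More generally, let $F$ be a polynomial in $v$ variables, of degree less than
$d_{i} \geq 2$ in the $i$-th one, and put $\Delta := d_{1} \cdots d_{v}$.
Theorem \ref{main} computes
\[
F(g_{1}, \ldots, g_{v}) \bmod h \qquad \text{at cost} \qquad
O\left( 8^{v} \, \T(n + \Delta) \right).
\]
It follows that, over any field, a polynomial of degree less than $d$ in each
of $v$ variables can be evaluated at $n$ arbitrary points in
$(n + d^{v})^{1+o(1)}$ operations as $d \to \infty$, uniformly in $v$ and $n$.
An algebraic algorithm of this kind was asked for in \cite[Section 8]{ghhks}.

The method is presented in analogy with the rational Landen transformation of Boros and Moll
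\cite{bm}. They integrate an even rational function without finding its poles
by repeating two steps: the denominator is replaced by a symmetric multiple,
and a reduction formula for symmetric denominators then halves the degree.
The outcome is a map on the coefficients that preserves both the integral and
the size of the integrand. In the coordinate $(z-i)/(z+i)$ their symmetry is a
change of sign, as is ours. Our integrals are
the residues
\begin{equation}
\operatorname*{Res}_{z=0} \;
\frac{\varphi(z)}{(y_{1} - g_{1}(z)) \cdots (y_{m} - g_{m}(z))} \;
\frac{dz}{z^{N}}, \label{integral}
\end{equation}
expanded in powers of $1/y_{1}, \ldots, 1/y_{m}$. Their reduction formula,
which halves $N$, appears in Section \ref{sec-reduc}.

The difficulty lies in the symmetrization. Multiplying the denominator of
(\ref{integral}) by its image under $z \to -z$ doubles the degree in {\em all}
the $y_{i}$, so each step enlarges the integrand by a factor of about
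$2^{m-1}$. Section \ref{sec-sym} replaces this product by a family of
symmetric relations, for which only {\em one} degree doubles at each step.
Such relations need not exist for the given $g_{i}$. They do exist for suitable
monomials $z^{w_{i}}$, and hence, as power series in $t$, along the line
\begin{equation}
a_{i} := z^{w_{i}} + t \, (g_{i} - z^{w_{i}}). \label{line}
\end{equation}
Moreover, they solve a Hankel system that is trivial at $t=0$, so a few terms
of these series can be found quickly. A few terms suffice, because the
coefficients of (\ref{integral}) that we need are polynomials of small degree
in $t$.

The resulting Landen transformation is constructed in Section
\ref{sec-landen}. It is applied to the modulus $z^{N}$ in Section
\ref{sec-series} and to arbitrary moduli in Section \ref{sec-general}, where
(\ref{problem}) is solved with $m$ close to $\sqrt{\log n}$. Section
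\ref{sec-examples} contains examples, and two computations with Hankel matrices
are collected in Appendix \ref{sec-hankel}.

Two questions are not settled here. We do not know if the factor
$2^{4 \sqrt{\log n}}$ in (\ref{bound}) can be removed, and the factor $8^{v}$
prevents an almost linear bound for polynomials of bounded degree in each of
many variables. The results are asymptotic, and no claim is made about speed
in practice.

\vskip 15pt

\no
{\bf Some history}. In 1978 Brent and Kung \cite{bk} computed (\ref{problem})
in $n^{(\omega+1)/2+o(1)}$ operations, where $\omega$ is the exponent of matrix
multiplication. N\"usken and Ziegler \cite{nz} extended their method to
bivariate evaluation. Over general fields the exponent was first brought below
$3/2$ by Neiger, Salvy, Schost and Villard \cite{nssv1}, whose randomized
algorithm has cost $O(n^{1.43})$. The same authors \cite{nssv2} have since
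reached the exponent $(\omega+3)/4$ for generic $g$. With the recent bound
$\omega \leq 9/4$ \cite{openai,abz} this gives $21/16$, and no value of
$\omega$ makes it less than $5/4$.

Almost linear bounds were known in special cases or in other models. Umans
\cite{umans} obtained one in small characteristic; see also \cite{bgkm}.
Kedlaya and Umans \cite{ku} treated all finite fields by lifting to the
integers, so that their algorithm counts bit operations and is not algebraic.
Their evaluation algorithm was extended in \cite{bggku,ghhks}. The analysis of
van der Hoeven and Lecerf \cite{hl1} bounds the overhead of their composition
algorithm by $2^{O(\sqrt{\log n \log \log n})}$, which is larger than the one in
(\ref{bound}). Andrews, Kumar and Rai \cite{akr} proved that, over an infinite
field, (\ref{problem}) is a {\em limit} of circuits of almost linear size. They
also use a deformation, but do not obtain an exact algorithm.

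The closest earlier work is that of Kinoshita and Li \cite{kl}, who solved the
case $h = z^{n}$ at cost $n \log^{O(1)} n$. Following Sch\"onhage \cite{scho}
and Bostan and Mori \cite{bomo}, they apply Graeffe's symmetrization
$Q(z)Q(-z)$ to the case $m=1$ of (\ref{integral}). Three other ideas are
borrowed. The passage from one variable of large degree to many of small degree
is that of \cite{umans,ku}. Chains of small relations were used for evaluation
and composition by van der Hoeven and Lecerf \cite{hl2,hl3} and by Neiger,
Rosenkilde and Solomatov \cite{nrs}; there the relations are {\em precomputed},
and the cost of finding them is not almost linear. Finally, expansion along a
line that starts at a convenient input is Strassen's device for avoiding
divisions \cite{strassen}, which Kaltofen \cite{kalt} applied to Hankel systems.
That device normally slows an algorithm down. Here it is what makes the
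relations cheap to find.

\section{A reduction formula for residues} \label{sec-reduc}

In this section we fix the notation and record the identity that halves the
order of the pole in (\ref{integral}).

Choose positive integers $\ell_{1}, \ldots, \ell_{m}$ and define
\[
L := \ell_{1} + \cdots + \ell_{m}, \qquad N := 2^{L}, \qquad
w_{i} := 2^{\ell_{1} + \cdots + \ell_{i-1}} \quad (1 \leq i \leq m+1).
\]
Let $D \leq N$ be a power of $2$, and introduce the rings
\[
R := K[t]/(t^{D}), \qquad A_{k} := R[z]/(z^{N/2^{k}}) \quad (0 \leq k \leq L).
\]
For $P \in A_{k}$, the {\em integral} $\oint P \in R$ is the coefficient of
$z^{N/2^{k}-1}$ in $P$, that is, the residue of $P \, dz/z^{N/2^{k}}$. The same
symbol denotes the coefficient of $z^{N-1}$ on $K[z]/(z^{N})$. For $k<L$ define
the $R$-linear map $\Lambda : A_{k} \to A_{k+1}$ and the homomorphism of
$R$-algebras $\sigma : A_{k+1} \to A_{k}$ by
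\[
\Lambda \Big( \sum_{e} c_{e} z^{e} \Big) := \sum_{e} c_{2e+1} z^{e},
\qquad \sigma(r(z)) := r(z^{2}).
\]
Thus $\Lambda$ is the direct image of forms under $z \to z^{2}$. This way of
viewing a rational Landen transformation is due to Hubbard and Moll \cite{hm}.

\begin{Lem}
\label{reduc}
Let $0 \leq k \leq L$, $P = \sum c_{e}z^{e} \in A_{0}$ and $r \in A_{k}$. Then
\begin{equation}
\Lambda^{k} P = \sum_{e} c_{2^{k}e + 2^{k} - 1} \, z^{e}, \qquad
\oint \Lambda^{k} P = \oint P, \label{iterate}
\end{equation}
and
\begin{equation}
\Lambda^{k} \left( \sigma^{k}(r) \, P \right) = r \, \Lambda^{k} P.
\label{redform}
\end{equation}
\end{Lem}

\begin{proof}
The first formula follows by induction on $k$, and its term with
$e = N/2^{k}-1$ gives the second. It also shows that multiplying $P$ by
$z^{2^{k}}$ multiplies $\Lambda^{k}P$ by $z$. Linearity now yields
(\ref{redform}).
\end{proof}

Now let $g_{1}, \ldots, g_{m} \in K[z]/(z^{N})$ and define $a_{i} \in A_{0}$ by
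(\ref{line}). For $\alpha \in \N^{m}$, where $\N = \{0,1,\ldots\}$, write
$a^{\alpha} = \prod a_{i}^{\alpha_{i}}$, $|\alpha| = \sum \alpha_{i}$ and
$w \cdot \alpha = \sum w_{i}\alpha_{i}$. Observe that
\begin{equation}
a^{\alpha} \equiv z^{w \cdot \alpha} \pmod{t}. \label{modt}
\end{equation}
The {\em moments} of a numerator $P \in A_{0}$ are the elements
\[
\mu_{k}^{P}(\alpha) := \Lambda^{k} \left( P \, a^{\alpha} \right) \in A_{k}.
\]
They are the coefficients of the integrand after $k$ reductions:
\[
G_{k}^{P} := \Lambda^{k} \left( \frac{P}{(y_{1} - a_{1}) \cdots (y_{m} - a_{m})}
\right) = \sum_{\alpha \in \N^{m}}
\frac{\mu_{k}^{P}(\alpha)}{y_{1}^{\alpha_{1}+1} \cdots y_{m}^{\alpha_{m}+1}}.
\]

Costs will be expressed in terms of $\M(n) := n \log n \log \log n$. Over any
$K$, polynomials of degree at most $n$ can be multiplied at cost $O(\M(n))$
\cite{ck}, and the same bound holds for the remainder on division by a monic
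polynomial \cite[Section 9.1]{gg}. By Kronecker substitution, polynomials in
three variables of degrees at most $n_{1}, n_{2}, n_{3} \geq 1$ can be
multiplied at cost $O(\M(n_{1}n_{2}n_{3}))$. These algorithms, and all of ours
up to Corollary \ref{cor-comp}, are straight-line programs with integer
constants and no divisions. All implied constants are absolute.

\section{Symmetric denominators} \label{sec-sym}

In this section we produce the relations that serve as denominators of
$G_{k}^{P}$, and show that they can be recovered from the moments.

For $0 \leq k \leq L$ let
\[
\Pi_{k} := \{ \alpha \in \N^{m} \; : \; \alpha_{i} < 2^{\ell_{i}}
\text{ for all } i, \; \; w \cdot \alpha < 2^{k} \}.
\]
The entries of $\alpha \in \Pi_{k}$ are consecutive blocks of binary digits of
$w \cdot \alpha$, so $\alpha \to w \cdot \alpha$ is a bijection from $\Pi_{k}$
onto $\{ 0, \ldots, 2^{k}-1 \}$. The set $\Pi_{k}$ is a box
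$\{ 0 \leq \alpha_{i} < s_{i} \}$. For $k = L$ its sides are
$s_{i} = 2^{\ell_{i}}$. For $k < L$, let $j$ be the index with
$w_{j} \leq 2^{k} < w_{j+1}$; then
\[
s_{i} = 2^{\ell_{i}} \text{ for } i<j, \qquad s_{j} = 2^{k}/w_{j}, \qquad
s_{i} = 1 \text{ for } i>j,
\]
and $\Pi_{k+1}$ is obtained from $\Pi_{k}$ by doubling the single side $s_{j}$.
The dependence of $j$ and $s$ on $k$ is left implicit. We write
$s\beta := (s_{1}\beta_{1}, \ldots, s_{m}\beta_{m})$.

\begin{Thm}
\label{thm-sym}
Let $0 \leq k < L$ and $\beta \in \N^{m}$. There is a unique family
$r_{\beta} = (r_{\beta,\gamma})_{\gamma \in \Pi_{k}}$ in $A_{k}$ such that
\begin{equation}
a^{s\beta} = \sum_{\gamma \in \Pi_{k}} \sigma^{k}(r_{\beta,\gamma}) \, a^{\gamma}.
\label{relation}
\end{equation}
For every $P \in A_{0}$ and $\alpha \in \N^{m}$ it satisfies
\begin{equation}
\mu_{k}^{P}(\alpha + s\beta) = \sum_{\gamma \in \Pi_{k}}
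\mu_{k}^{P}(\alpha + \gamma) \, r_{\beta,\gamma}. \label{recur}
\end{equation}
Moreover, the matrix
$H_{k} := \left( \mu_{k}^{1}(\alpha + \gamma) \right)_{\alpha, \gamma \in \Pi_{k}}$
is congruent modulo $t$ to a permutation matrix that does not depend on the
$g_{i}$, and $r_{\beta}$ is the only solution of
\begin{equation}
H_{k} \, r_{\beta} = \left( \mu_{k}^{1}(\alpha + s\beta) \right)_{\alpha \in \Pi_{k}}.
\label{hankel}
\end{equation}
\end{Thm}

\begin{proof}
Consider the $R$-linear map
\[
A_{k}^{\Pi_{k}} \to A_{0}, \qquad
(r_{\gamma}) \mapsto \sum_{\gamma} \sigma^{k}(r_{\gamma}) \, a^{\gamma}.
\]
Both sides are free of rank $N$. By (\ref{modt}), the basis vector with entry
$z^{e}$ in position $\gamma$ is sent, modulo $t$, to
$z^{2^{k}e + w \cdot \gamma}$. For $0 \leq e < N/2^{k}$ and
$\gamma \in \Pi_{k}$ these exponents run once through $0, \ldots, N-1$. The
determinant of the map is therefore $\pm 1$ modulo $t$, and it is a unit because
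$t$ is nilpotent. This proves the existence and uniqueness of $r_{\beta}$.

To obtain (\ref{recur}), multiply (\ref{relation}) by $P a^{\alpha}$, apply
$\Lambda^{k}$ and use (\ref{redform}). The case $P=1$ gives (\ref{hankel}).

Finally, the entry $(\alpha, \gamma)$ of $H_{k}$ is congruent modulo $t$ to
$\Lambda^{k}(z^{e})$, where
$e = w \cdot \alpha + w \cdot \gamma \leq 2^{k+1}-2$. By (\ref{iterate}) this is
$1$ if $e = 2^{k}-1$, and $0$ otherwise. The former case occurs exactly once in
each row and each column. In particular $\det H_{k}$ is a unit, and
(\ref{hankel}) has only one solution.
\end{proof}

\no
{\bf Note}. Put $Q_{k,\beta}(z,y) := y^{s\beta} - \sum r_{\beta,\gamma}(z) \,
y^{\gamma}$. Identity (\ref{recur}) says that $Q_{k,\beta} \, G_{k}^{P}$ has no
term in which all the $y_{i}$ have negative exponents. For $m=1$ this means that
$Q_{k,1}$ is a denominator of $G_{k}^{P}$ in the usual sense, and the uniqueness
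in (\ref{relation}) gives
\[
Q_{k+1,1}(z^{2},y) = Q_{k,1}(z,y) \, Q_{k,1}(-z,y).
\]
This is the symmetrization of \cite{bm} and \cite{kl}. For every $m$, the
polynomial $Q_{k,\beta}$ involves at most $2^{k}+1$ monomials in $y$.

\section{A Landen transformation in several variables} \label{sec-landen}

We now combine symmetrization and reduction into a map on finitely many
coefficients.

Let $\Omega_{k} := \{ \alpha \in \N^{m} : \alpha_{i} < 2s_{i} \text{ for all }
i \}$ be the box whose sides are twice those of $\Pi_{k}$. It contains
$\Pi_{k} + \Pi_{k}$. For $k<L$ let $\mathbf{e}_{j}$ be the $j$-th unit vector
and let $B_{k}$ be the set of the $2^{m+1}$ vectors $\beta \in \N^{m}$ with
$\beta_{j} \leq 3$ and $\beta_{i} \leq 1$ for $i \neq j$. Then
\begin{equation}
\Omega_{k+1} \; = \; \Omega_{k} \cup (\Omega_{k} + 2s_{j}\mathbf{e}_{j})
\; = \; \bigcup_{\beta \in B_{k}} (\Pi_{k} + s\beta). \label{tiling}
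\end{equation}

Fix $\varphi \in K[z]/(z^{N})$. The transformation acts simultaneously on the
$L+2$ numerators in the list
\[
\Num := ( \varphi, \, 1, \, b_{0}, \ldots, b_{L-1} ), \qquad
b_{k} := a_{j}^{2s_{j}},
\]
where $j$ and $s_{j}$ are those attached to $k$. Define
\[
\bx_{k} := \left( \mu_{k}^{P}(\alpha) \; : \; P \in \Num, \;
\alpha \in \Omega_{k} \right).
\]
The box $\Omega_{k}$ has $2^{m+k}$ points and $A_{k}$ has rank $ND/2^{k}$ over
$K$. Thus $\bx_{k}$ consists of $(L+2) \, 2^{m}ND$ elements of $K$, a number
that is independent of $k$.

\begin{Thm}
\label{thm-landen}
For $0 \leq k < L$ there is a polynomial map $\Phi_{k}$, independent of
$\varphi$ and the $g_{i}$, such that
\[
\bx_{k+1} = \Phi_{k}(\bx_{k}).
\]
It can be evaluated at cost $O\left( 2^{m} L \, \M(2^{m}ND) \right)$.
\end{Thm}

\begin{proof}
The first step is to find the denominators. By the definition of $b_{k}$,
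\[
\mu_{k}^{1}(\alpha + 2s_{j}\mathbf{e}_{j}) = \mu_{k}^{b_{k}}(\alpha).
\]
The first equality in (\ref{tiling}) now shows that $\bx_{k}$ contains the
values of $\mu_{k}^{1}$ on all of $\Omega_{k+1}$. It therefore contains $H_{k}$
and, by the second equality, the right hand side of (\ref{hankel}) for every
$\beta \in B_{k}$. Theorem \ref{thm-sym} allows us to apply Lemma
\ref{lem-solve} with $\Pi = \Pi_{k}$, $E = N/2^{k}$ and $\delta = D$. Since
$D \leq 2^{L}$, each $r_{\beta}$ is found at cost $O(L \, \M(2^{m}ND))$.

Next, let $P \in \Num$ and $\beta \in B_{k}$. For $\alpha \in \Pi_{k}$, the
right hand side of (\ref{recur}) involves $\mu_{k}^{P}$ only on $\Omega_{k}$.
Lemma \ref{lem-mult} thus gives $\mu_{k}^{P}$ on $\Pi_{k} + s\beta$ at cost
$O(\M(2^{m}ND))$. There are $(L+2) \, 2^{m+1}$ pairs $(P,\beta)$, and by
(\ref{tiling}) they supply every $\mu_{k}^{P}$ on $\Omega_{k+1}$.

The last step is the reduction
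$\mu_{k+1}^{P}(\alpha) = \Lambda \, \mu_{k}^{P}(\alpha)$ for
$\alpha \in \Omega_{k+1}$, which only discards coefficients.
\end{proof}

Iterating the transformation evaluates the integral (\ref{integral}).

\begin{Cor}
\label{cor-int}
Given $\varphi, g_{1}, \ldots, g_{m} \in K[z]/(z^{N})$, all the integrals
\[
I_{\alpha} := \oint \varphi \, g_{1}^{\alpha_{1}} \cdots g_{m}^{\alpha_{m}},
\qquad \alpha \in \Pi_{L}, \quad |\alpha| < D,
\]
can be computed at total cost $O(4^{m} N D L^{4})$.
\end{Cor}

\begin{proof}
The $b_{k}$ are the powers $a_{i}^{2}, a_{i}^{4}, \ldots, a_{i}^{2^{\ell_{i}}}$
for $1 \leq i \leq m$, and $\Omega_{0} = \{0,1\}^{m}$. Hence $\bx_{0}$ is
obtained by $O(2^{m}L)$ products in $A_{0}$, each of cost $O(\M(ND))$. Now apply
$\Phi_{0}, \ldots, \Phi_{L-1}$. As $2^{m}ND \leq N^{3}$, the total cost is
\[
O\left( 2^{m} L^{2} \, \M(2^{m}ND) \right) = O(4^{m}NDL^{4}).
\]
We have $A_{L} = R$, so the invariance of the integral in (\ref{iterate}) shows
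that $\bx_{L}$ contains
\[
\mu_{L}^{\varphi}(\alpha) = \oint \varphi \, a^{\alpha} \; \in \; K[t]/(t^{D})
\]
for each $\alpha \in \Pi_{L}$. Before reduction modulo $t^{D}$, the coefficient
of $z^{N-1}$ in $\varphi \, a^{\alpha}$ is a polynomial in $t$ of degree at most
$|\alpha|$, whose value at $t=1$ is $I_{\alpha}$. If $|\alpha| < D$, the
reduction loses none of its terms. Thus $I_{\alpha}$ is the sum of the $D$
coefficients of $\mu_{L}^{\varphi}(\alpha)$, and at most $ND$ further additions
complete the computation.
\end{proof}

\section{The power series case} \label{sec-series}

In this section we pass from integrals to composition modulo $z^{N}$. The tool
is the theorem of Baur and Strassen \cite{bs}: {\em if a polynomial is computed
by a straight-line program of length $C$, then all of its first partial
derivatives are computed together by one of length $O(C)$}. The second program
applies the chain rule to the first in reverse order, so it is explicit and
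introduces no divisions.

\begin{Thm}
\label{thm-series}
Let $F \in K[y_{1}, \ldots, y_{m}]$ have degree less than $2^{\ell_{i}}$ in
$y_{i}$ and total degree less than $D$, and let
$g_{1}, \ldots, g_{m} \in K[z]/(z^{N})$. Then
\[
F(g_{1}, \ldots, g_{m}) \bmod z^{N}
\]
can be computed at cost $O(4^{m}NDL^{4})$.
\end{Thm}

\begin{proof}
Write $F = \sum F_{\alpha} y^{\alpha}$ and
$\varphi = \sum_{e<N} \varphi_{e}z^{e}$. It suffices to treat the case in which
the coefficients of $F$, $\varphi$ and the $g_{i}$ are independent
indeterminates over $\mathbb{Z}$. The polynomial $F$ has at most $N$ terms, so
Corollary \ref{cor-int} gives a program of length $O(4^{m}NDL^{4})$ for
\[
J := \sum_{\alpha} F_{\alpha} I_{\alpha} =
\oint \varphi \, F(g_{1}, \ldots, g_{m}).
\]
The derivative $\partial J/\partial \varphi_{e}$ is the coefficient of
$z^{N-1-e}$ in $F(g_{1}, \ldots, g_{m})$. Apply the theorem of Baur and Strassen
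and set $\varphi = 0$.
\end{proof}

\section{The general case} \label{sec-general}

A composition of small total degree can be expanded in full before it is
divided by $h$. We reach this situation by cutting the exponents into blocks of
binary digits, as in \cite{umans,ku}.

\begin{Thm}
\label{main}
Let $K$ be a commutative ring. Let $F \in K[x_{1}, \ldots, x_{v}]$ have degree
less than $d_{i}$ in $x_{i}$, where $d_{i} \geq 2$, and put
$\Delta := d_{1} \cdots d_{v}$. Let $h \in K[z]$ be monic of degree $n \geq 1$
and let $g_{1}, \ldots, g_{v} \in K[z]$ have degree less than $n$. Then
$F(g_{1}, \ldots, g_{v}) \bmod h$ can be computed, without divisions or tests,
at cost
\begin{equation}
O\left( 8^{v} \, (n + \Delta) \, 2^{4\sqrt{\log \Delta}} \,
\log^{6}(n + \Delta) \right). \label{maincost}
\end{equation}
\end{Thm}

\begin{proof}
Define
\[
\ell := \left\lceil \sqrt{\log \Delta} \, \right\rceil, \qquad
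\nu_{i} := \lceil \log d_{i} \rceil, \qquad
m_{i} := \lceil \nu_{i}/\ell \rceil = \lceil (\log d_{i})/\ell \rceil,
\]
and let $\nu := \sum \nu_{i}$ and $m := \sum m_{i}$. Since
$v \leq \log \Delta$, we have
\begin{equation}
m \leq v + \sqrt{\log \Delta} \leq 2 \log \Delta, \qquad
2^{\nu} \leq 2^{v} \Delta. \label{sizes}
\end{equation}
An exponent of $x_{i}$ in $F$ has at most $\nu_{i}$ binary digits. Cut these,
starting with the lowest, into $m_{i}-1$ blocks of length $\ell$ and one block
of length between $1$ and $\ell$. Renaming the monomials of $F$ accordingly
produces a polynomial $F^{*}$ in $m$ variables $y_{i,e}$, with
$0 \leq e < m_{i}$, which becomes $F$ under the substitution
$y_{i,e} = x_{i}^{2^{\ell e}}$. Put
\[
g_{i,e}^{*} := g_{i}^{2^{\ell e}} \bmod h.
\]
These remainders are found by at most $\nu$ squarings modulo $h$, at cost
$O(\nu \, \M(n))$, and
\[
F(g_{1}, \ldots, g_{v}) \equiv F^{*}(g^{*}) \pmod{h}.
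\]

Let $D$ be the least power of $2$ with $D \geq m \, 2^{\ell}$, and let
\[
N = 2^{L} := D \times 2^{\max( \nu, \, \lceil \log n \rceil )}.
\]
The total degree of $F^{*}$ is less than $D$. Thus $F^{*}(g^{*}) \in K[z]$ has
degree less than $Dn \leq N$, and it equals its own remainder modulo $z^{N}$.
Take for $\ell_{1}, \ldots, \ell_{m}$ the lengths of the $m$ blocks, with the
last one increased by $L - \nu$ so that their sum is $L$. Theorem
\ref{thm-series} then computes $F^{*}(g^{*})$ at cost $O(4^{m}NDL^{4})$, and one
division by $h$, of cost $O(\M(N))$, gives the result.

The first of these two costs dominates all the others. To estimate it, use
(\ref{sizes}) to obtain
\[
4^{m} \leq 4^{v} \, 2^{2\sqrt{\log \Delta}}, \qquad
D \leq 8 \, (\log \Delta) \, 2^{\sqrt{\log \Delta}}, \qquad
N \leq 2^{v} D \, (n + \Delta).
\]
In particular $L = O(\log (n + \Delta))$, and (\ref{maincost}) follows.
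\end{proof}

The case $v=1$ solves the problem stated in the Introduction.

\begin{Cor}
\label{cor-comp}
Let $K$ be a commutative ring, let $h \in K[z]$ be monic of degree $n$, and let
$f, g \in K[z]$ satisfy $\deg f \leq n$ and $\deg g < n$. Then $f(g) \bmod h$
can be computed with
\[
O\left( n \, 2^{4\sqrt{\log n}} \, \log^{6} n \right) = n^{1+o(1)}
\]
additions, subtractions and multiplications in $K$.
\end{Cor}

From now on $K$ is a field, and the programs may use fixed constants of $K$.

\begin{Cor}
\label{cor-eval}
Let $F$, $v$ and $\Delta$ be as in Theorem \ref{main}. The values of $F$ at any
$n$ points of $K^{v}$ can be computed at cost $O(8^{v} \, \T(n+\Delta))$ if $K$
has at least $n$ elements, and at cost $O(8^{v} \, \T(n+\Delta) \log^{2} n)$
otherwise.
\end{Cor}

\begin{proof}
Let the points be $p_{1}, \ldots, p_{n}$. Suppose first that $K$ contains
distinct elements $c_{1}, \ldots, c_{n}$. Put $h := \prod (z - c_{e})$, and let
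$g_{i}$ be the polynomial of degree less than $n$ whose value at $c_{e}$ is the
$i$-th coordinate of $p_{e}$. Then $F(p_{e})$ is the value at $c_{e}$ of
$F(g_{1}, \ldots, g_{v}) \bmod h$. Forming $h$, and interpolating or evaluating
at the $c_{e}$, have cost $O(\M(n) \log n)$ each \cite[Chapter 10]{gg}, so the
result follows from Theorem \ref{main}.

If $K$ has fewer than $n$ elements, work in a fixed extension of degree
$\lceil \log n \rceil$. An operation there costs $O(\log^{2} n)$ operations in
$K$.
\end{proof}

\no
{\bf Note}. If all the $d_{i}$ equal $d$, then $8^{v} = \Delta^{3/\log d}$. The
cost in Corollary \ref{cor-eval} is therefore $(n + d^{v})^{1+o(1)}$ as
$d \to \infty$, whatever the number of variables.

\section{Examples} \label{sec-examples}

The first example follows one step of the transformation. The others are
applications of Section \ref{sec-general}.

\vskip 10pt

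\no
{\bf Example 1}. Let $(\ell_{1}, \ell_{2}) = (1,2)$, so that $N=8$ and
$(w_{1},w_{2}) = (1,2)$. Take $D=4$, $g_{1} = z^{2}$, $g_{2} = z$ and
$\varphi = z^{3} + z^{4}$. With $u := 1-t$ we have
\[
a_{1} = uz + tz^{2}, \qquad a_{2} = tz + uz^{2}.
\]
At level $k=1$ the box is $\Pi_{1} = \{ (0,0), (1,0) \}$. For $\beta = (0,3)$
the matrix and the solution of (\ref{hankel}) are
\[
H_{1} = \begin{bmatrix} 0 & u \\ u & 2tuz \end{bmatrix}, \qquad
r_{\beta} = \begin{bmatrix}
(3t^{2}u - t^{4}/u) \, z^{2} + (u^{3} - 3t^{2}u) \, z^{3} \\
(t^{3}/u) \, z + 3tu \, z^{2} \end{bmatrix},
\]
written before truncation in $t$. The pole at $t=1$ reflects the fact that
$g_{2}^{3}$ is not a combination of $1$ and $g_{1}$ with even coefficients.
Nevertheless, from $\mu_{1}^{\varphi}(0,0) = z$ and
$\mu_{1}^{\varphi}(1,0) = z^{2}$, formula (\ref{recur}) gives, modulo $z^{4}$,
\[
\mu_{1}^{\varphi}(0,3) = \left( 3t^{2}u + \frac{t^{3} - t^{4}}{u} \right) z^{3}
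= (3t^{2} - 2t^{3}) \, z^{3}.
\]
The pole has cancelled, and the sum of the coefficients is the correct value
$\oint \varphi \, g_{2}^{3} = 1$.

\vskip 10pt

\no
{\bf Example 2}. Bivariate evaluation. By Corollary \ref{cor-eval}, a
polynomial of degree less than $d$ in each of two variables can be evaluated at
$d^{2}$ points of $K^{2}$ in $d^{2+o(1)}$ operations. The points need not be
generic or distinct, and nothing that depends on them is precomputed.

\vskip 10pt

\no
{\bf Example 3}. Power projection. Let $\lambda$ be a linear form on
$K[z]/(h)$, given by its values on $1, z, \ldots, z^{n-1}$. The numbers
\[
\lambda(1), \; \lambda(g), \; \ldots, \; \lambda(g^{n})
\]
are the partial derivatives of $\lambda(f(g) \bmod h)$ with respect to the
coefficients of $f$. Corollary \ref{cor-comp} and the theorem of Baur and
Strassen compute them at cost $O(\T(n))$.

\vskip 10pt

\no
{\bf Example 4}. Characteristic polynomials. Assume that $K$ has characteristic
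$0$ or greater than $n$, and consider
\[
\chi(y) := \prod_{h(\zeta) = 0} (y - g(\zeta)),
\]
with the roots counted according to multiplicity. One can pass between a monic
polynomial of degree $n$ and the first $n$ power sums of its roots at cost
$O(\M(n))$ in either direction \cite[Section 2]{bfss}. The power sums for $h$
give the trace form on $K[z]/(h)$. Example 3 then gives the traces of
$g, \ldots, g^{n}$, which are the power sums for $\chi$. This standard route now
produces $\chi$ at cost $O(\T(n))$.

\appendix
\section{Two Hankel computations} \label{sec-hankel}

The two lemmas below use standard techniques, Kronecker substitution and
lifting by halves. Proofs are included because the dependence on $m$ matters.

Let $\Pi = \{ 0 \leq \alpha_{i} < s_{i} \}$ and
$\Omega = \{ 0 \leq \alpha_{i} < 2s_{i} \}$ be boxes in $\N^{m}$, let
$E \geq 1$, and let $\delta$ be a power of $2$. Put
$S := K[z,t]/(z^{E}, t^{\delta})$ and $W := 2^{m} \, |\Pi| \, E$. Given a
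function $\mu : \Omega \to S$, define the matrix
\[
H := \left( \mu(\alpha + \gamma) \right)_{\alpha, \gamma \in \Pi}.
\]

\begin{Lem}
\label{lem-mult}
For $r \in S^{\Pi}$, the vector $Hr$ can be computed from $\mu$ and $r$ at cost
$O(\M(W\delta))$.
\end{Lem}

\begin{proof}
Let $V := |\Omega| = 2^{m} |\Pi|$. The additive map
$\kappa(\alpha) := \sum_{i} \alpha_{i} \prod_{e<i} (2s_{e})$ is a bijection from
$\Omega$ onto $\{ 0, \ldots, V-1 \}$. If $\alpha, \gamma \in \Pi$, then
$\alpha + \gamma \in \Omega$, so the only $\eta \in \Omega$ with
$\kappa(\eta) = \kappa(\alpha) + \kappa(\gamma)$ is $\alpha + \gamma$. It
follows that the entry $\alpha$ of $Hr$ is the coefficient of
$X^{V + \kappa(\alpha)}$ in
\[
\Big( \sum_{\eta \in \Omega} \mu(\eta) \, X^{\kappa(\eta)} \Big) \times
\Big( \sum_{\gamma \in \Pi} r_{\gamma} \, X^{V - \kappa(\gamma)} \Big).
\]
This is one product of polynomials in $X, z, t$ of degrees at most
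$V, E, \delta$, and $VE = W$.
\end{proof}

\begin{Lem}
\label{lem-solve}
Suppose that $H$ is congruent modulo $t$ to a permutation matrix fixed in
advance. For $c \in S^{\Pi}$, the solution of $Hr = c$ can be computed from
$\mu$ and $c$, without divisions, at cost $O(\M(W\delta) \log (2\delta))$.
\end{Lem}

\begin{proof}
For $\delta = 1$ the solution is a fixed permutation of $c$. For $\delta > 1$,
first solve the system modulo $t^{\delta/2}$, obtaining a vector $r'$ of degree
less than $\delta/2$ in $t$. Lemma \ref{lem-mult} gives
\[
c - Hr' = t^{\delta/2} \, c',
\]
where $c'$ is read off from the upper half of the coefficients. Next solve
$Hr'' \equiv c'$ modulo $t^{\delta/2}$. Then $r = r' + t^{\delta/2} r''$
satisfies $Hr = c$. The cost $C(\delta)$ obeys
\[
C(\delta) \leq 2 \, C(\delta/2) + O(\M(W\delta)),
\]
and the stated bound follows because $\M(x)/x$ is nondecreasing.
\end{proof}

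\end{document}
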